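\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\def\R{\mathbb R}\def\Z{\mathbb Z}\def\Q{\mathbb Q}\def\T{\mathbb T}
\def\E{\mathbb E}\def\P{\mathbb P}
\def\K{\mathcal K}\def\X{\mathcal X}\def\ep{\epsilon}
\DeclareMathOperator{\Ent}{Ent}
\DeclareMathOperator{\KL}{KL}
\newtheorem{lem}{Lemma}[section]
\newtheorem{thm}[lem]{Theorem}
\newtheorem{pro}[lem]{Proposition}
\newtheorem{cor}[lem]{Corollary}
\theoremstyle{remark}
\newtheorem*{rem}{Remark}
\numberwithin{equation}{section}

\begin{document}
\title[Algebraic numbers in the triadic Cantor set]{Mahler's question on algebraic numbers in the triadic Cantor set: the counting theory}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Mahler asked whether every irrational point of the triadic Cantor set $\K$ is transcendental. We show that any finitely generated group of algebraic numbers contains at most $H^{o(1)}$ counterexamples of height at most $H$. In particular, if $\theta$ is an algebraic irrational, then only $H^{o(1)}$ of the multiples $h\theta$ with $h\le H$ lie in $\K$ modulo one. The same holds for any omitted word in any base. The proof rests on an inverse theorem, valid for all real $\theta$, for rotations which visit a Cantor set polynomially often.
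\end{abstract}
\maketitle

\section{Introduction}
Diophantine approximation on fractals studies how rational and algebraic numbers are placed relative to sets defined by digits. Let $\K$ be the triadic Cantor set and $\gamma=\log_32$ its dimension. In 1984, Mahler \cite{M84} asked
\begin{itemize}
\item how well the irrational points of $\K$ can be approximated by rationals, inside or outside $\K$;
\item whether all irrational points of $\K$ are transcendental.
\end{itemize}

The first question has produced a rich theory. Levesley, Salp \& Velani \cite{LSV} treated triadic rationals, B\'enard, He \& Zhang \cite{BHZ} proved Khintchine's theorem for the Cantor measure, and Chow \& Yu \cite{CY} proved its dyadic analogue. For rationals inside $\K$, Tan, Wang \& Wu \cite{TWW} obtained a zero-one law for the height given by the periodic expansion. They also explained how the convergence theory for the true denominator depends on counting the rationals of bounded height in $\K$. For this counting problem see \cite{BFR,CVY,Dav}.

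This paper concerns the counting problem attached to the second question. The question itself is open. The known restrictions on the digits of a single algebraic number are too weak to decide it; a representative one is the following.

\begin{thm}[Adamczewski \& Bugeaud, \cite{AB}]
If $p(k)$ is the number of words of length $k$ in the base $b$ expansion of an algebraic irrational, then $p(k)/k\to\infty$.
\end{thm}

More can be said about the multiples of a number.

\begin{thm}[Mahler, \cite{M73}]
For any irrational $\theta$ and any word of length $k$ in base $b$, there is $1\le h<b^{2k+1}$ such that the word occurs infinitely often in the expansion of $h\theta$.
\end{thm}

By the work of Alon \& Peres \cite{AP} and Berend \& Peres \cite{BP}, such $h$ even have density one. So one is led to the size of the exceptional set, and in particular to
$$N_\theta(H)=\sharp\{h\in\Z: 0<|h|\le H,\ h\theta\in\K+\Z\}.$$
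A positive answer to Mahler's question means that $N_\theta$ vanishes for every algebraic irrational $\theta$. A single counterexample $\theta$ has $N_\theta(H)\ge\log_3H$. In the other direction, Roth's theorem separates the points $h\theta$ by $\gg H^{-1-\ep}$, which gives $N_\theta(H)\ll H^{\gamma+\ep}$. We know of no earlier improvement on the exponent $\gamma$, and it is attained by some transcendental numbers (Section 7). We show that for algebraic numbers the true exponent is zero.

Fix an integer $b\ge2$ and let $\T=\R/\Z$. Given $\theta\in\R^r$ and intervals $I_0,I_1,\dots\subset\T$ of length $\delta$, define
$$\X(\theta,H,C)=\Big\{h\in\Z^r: |h|\le H,\ \ b^jh\cdot\theta\notin I_j\ \text{ for all }0\le j<C\log H\Big\}.$$

\begin{thm}\label{t1}
For any $r\ge1$ and $\ep,\delta>0$ there is $C=C(b,r,\ep,\delta)$ with the following property. Let $\theta_1,\dots,\theta_r$ be real algebraic numbers such that $1,\theta_1,\dots,\theta_r$ are linearly independent over $\Q$. Then for all large $H$, uniformly in the intervals $I_j$,
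$$\sharp\X(\theta,H,C)\le H^{\ep}.$$
\end{thm}

\begin{cor}\label{c1} Let $\theta$ be as in Theorem \ref{t1} and let $\ep>0$.
\begin{enumerate}
\item Any given word occurs among the first $O(\log H)$ base $b$ digits of $h\cdot\theta$ mod $1$, for all but $O(H^\ep)$ vectors $|h|\le H$. In particular, when $r=1$, $N_\theta(H)\ll H^\ep$.
\item For any real number field, $\K$ contains $O(H^\ep)$ integers of the field whose conjugates are all at most $H$ in modulus.
\item The set of $x\in\K$ with $\|h\cdot\theta-x\|<|h|^{-v}$ for infinitely many $h$ has Hausdorff dimension $o(1/v)$ as $v\to\infty$.
\end{enumerate}
\end{cor}

Algebraicity enters only at the last step. The main work is the following inverse theorem. It says that if polynomially many multiples of $\theta$ omit a word, then a single multiple has a bounded number of runs of the digit $0$ or $b-1$, of very large total length.

\begin{thm}\label{t2}
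For any $b,r$ and $\alpha,\delta,A>0$ there are $C,p_0,H_0$ with the following property. Let $\theta\in\R^r$ be arbitrary, $H\ge H_0$, and $\sharp\X(\theta,H,C)\ge H^\alpha$. Then there exist $h\in\Z^r$ with $0<|h|\le H\log H$ and integers $m\ge1$, $1\le p\le p_0$, $0\le j_1<\dots<j_p\le C\log H$ with $j_{i+1}\ge j_i+m$, such that
\begin{equation}\label{runs}
\prod_{i=1}^p\max\big\{\|b^{j_i}h\cdot\theta\|,\ b^{-m}\big\}\le H^{-A}.
\end{equation}
\end{thm}

This also has a consequence for Mahler's first question.

\begin{thm}\label{t3}
Fix a finite set of primes not dividing $b$. For any $\ep,\delta>0$ there is $C$ such that, for all large $q$ composed of these primes, at most $q^\ep$ residues $a$ mod $q$ satisfy $b^ja/q\notin I_j$ for all $j<C\log q$. In particular, the set of $x\in\K$ with $|x-a/2^k|<2^{-kv}$ for infinitely many $(a,k)$ has Hausdorff dimension $o(1/v)$.
\end{thm}

With $3^k$ in place of $2^k$ the dimension is $\gamma/v$ \cite{LSV}. For $2^k$, the heuristics of Bugeaud \& Durand \cite{BD} suggest that it vanishes for large $v$.

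To prove Theorem \ref{t2}, we study random sums of about $\ep\log H$ of the points $b^j\theta$. If $\X$ is large, every such sum is far from uniform at scale $1/H$, for an $\ep$ which does not depend on $C$. This may be viewed as an entropy relative of Chang's theorem on large spectra \cite{Ch}. On the other hand, for every $\theta$, some such sum is almost invariant under translation by $b^j\theta$ for all $j$ in a few long intervals. Here we use Bourgain's method from the theory of sharp thresholds \cite{Fr}. The idea of combining sharp thresholds with symmetry comes from coding theory \cite{Ku}. The two facts together give \eqref{runs}. Such runs are then excluded by the Subspace Theorem, in the manner of \cite{CZ,AB}.

Section 2 collects the standard tools. The entropy bound is proved in Section 3. Section 4 contains two probabilistic lemmas, which yield the almost invariance in Section 5. The theorems are deduced in Section 6, and Section 7 discusses their limits.

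\section{Preliminaries}

\subsection{Notation}\

We write $e(x)=e^{2\pi ix}$, $\|x\|$ for the distance to $\Z$, $|h|$ for the supremum norm, and
$$n=\log H,\qquad g_j=b^j\theta\in\T^r\quad(j\ge0).$$
The indices $j$ are called {\em positions}. In Sections 3 and 5, $H$ is large in terms of all other parameters, uniformly in $\theta$ and the $I_j$.

Random variables in a sum are independent. The sum of $k$ copies of $Y$ is $Y^{*k}$. We call $Y$ a {\em summand} of any variable distributed as $Y+U$.

A {\em profile} is a finitely supported sequence $\lambda=(\lambda_j)$ of non-negative reals. Its {\em mass} is $|\lambda|=\sum\lambda_j$. Let $S_\lambda=(S_j)$ consist of independent Poisson variables with means $\lambda_j$. We also regard it as a random multiset of positions. For a multiset $S$ put $g(S)=\sum S_jg_j$. Let $G_\sigma$ be the centred Gaussian of covariance $\sigma^2\mathrm{Id}$, reduced modulo $\Z^r$, and put
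$$Y(\lambda,\sigma)=g(S_\lambda)+G_\sigma .$$
A variable $Y$ with a Gaussian summand is called {\em smooth}. It has a smooth positive density $p$, and $p_j=p(\cdot-g_j)$ denotes the density of $Y+g_j$.

\subsection{Entropy}\

We use $\Ent$ for Shannon entropy and for differential entropy on $\T^r$, $I$ for mutual information and $\KL$ for relative entropy. The following facts are standard \cite{CT}. The first goes back to Kaimanovich \& Vershik \cite{KV}.

\begin{lem}\label{ent} Let $Y$ be smooth.
\begin{enumerate}
\item $\Ent(Y+U)-\Ent Y=I(U;Y+U)\ge0$, and this does not increase when an independent variable is added to $Y$. Hence
$$\Ent\Big(Y+\sum U_i\Big)\le\Ent Y+\sum I(U_i;Y+U_i).$$
\item $\Ent Y\le\Ent(QY)\le0$ for integers $Q\ge1$, and $\Ent G_\sigma=r\log\sigma+O(1)$ for $\sigma\le1$.
\item $I(U;Y+U)\le\sup_u\KL(Y+u\,\|\,\psi)$ for any density $\psi$, where $u$ runs over the values of $U$.
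\item $\mu_1(E)\log(1/\mu_0(E))\le\KL(\mu_1\|\mu_0)+1$ for probability measures $\mu_0,\mu_1$ and any event $E$.
\item (Fano) If $J$ is uniform on $M$ values and can be guessed from $Z$ with probability $\beta$, then $I(J;Z)\ge\beta\log M-\log2$.
\end{enumerate}
\end{lem}

\subsection{Inequalities on product spaces}\

The first is a Poisson form of the blowing-up lemma \cite{Mar}.

\begin{lem}\label{blow}
If $|\lambda|\le t$ and $\P(S_\lambda\in\mathcal G)\ge e^{-u}$ with $0<u\le t$, then the $\ell^1$ distance $F$ from $S_\lambda$ to $\mathcal G$ satisfies $\E F\le2\sqrt{ut}$.
\end{lem}
\begin{proof}
Approximate each Poisson variable by a sum of Bernoulli variables. The Doob martingale of $F$ then has increments at most $1$ and total conditional variance at most $t$. Hence $\E e^{s(\E F-F)}\le e^{s^2t}$ for $0\le s\le1$, and so $s\E F\le u+s^2t$. Take $s=\sqrt{u/t}$.
\end{proof}

A function $f$ of independent variables $x_a$ has an orthogonal (Hoeffding) decomposition $f=\sum_Tf^T$. Here $f^T$ depends only on $x_T=(x_a)_{a\in T}$ and has mean zero in each of these variables.

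\begin{lem}[Bourgain, \cite{Fr}; see {\cite[Chapter 10]{OD}}]\label{bour}
For $q\ge2$,
$$\E|f|^q\le\E\Big(\sum_T(4q)^{|T|}(f^T)^2\Big)^{q/2}.$$
\end{lem}
\begin{proof}
Let $X$ have mean zero, let $X'$ be an independent copy and let $\varsigma$ be a random sign. By convexity, for any constant $c$,
$$\|c+X\|_q\le\|c+\varsigma(X-X')\|_q\le\|c+2\varsigma X\|_q.$$
Applying this in each variable replaces $f^T$ by $2^{|T|}f^T\prod_{a\in T}\varsigma_a$. Now use Bonami's inequality
$\|\sum c_T\prod_{a\in T}\varsigma_a\|_q^2\le\sum(q-1)^{|T|}c_T^2$ in the signs.
\end{proof}

\subsection{Subspace Theorem}\

For a finite set $\Sigma$ of primes put $|X|_\Sigma=\prod_{\ell\in\Sigma}|X|_\ell$.

\begin{thm}[Schmidt, Schlickewei; see {\cite[Chapter 7]{BG}}]\label{sub}
Let $d\ge2$, let $L_1,\dots,L_d$ be linearly independent linear forms in $d$ variables with real algebraic coefficients, and let $\ep>0$. The non-zero $X\in\Z^d$ with $\prod_a|L_a(X)|\,|X_a|_\Sigma\le|X|^{-\ep}$ lie in finitely many proper subspaces of $\Q^d$.
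\end{thm}

\section{Entropy part}

\begin{pro}\label{pA}
There is $\ep_0=\ep_0(r,\alpha,\delta)\in(0,1)$ such that the following holds for every $C\ge1$ and all large $H$. If $\X=\X(\theta,H,C)$ has at least $H^\alpha$ elements, then
$$\Ent Y(\lambda,1/H)\le-\alpha n/2$$
for every profile $\lambda$ supported in $[0,Cn)$ with $|\lambda|\le\ep_0n$.
\end{pro}

The point is that $\ep_0$ does not depend on $C$. We first treat profiles with small support, and then show that one of them controls all others.

In this section all positions lie in $[0,Cn)$. Let $a_1$ be a large constant depending on $r,\alpha,\delta$, and put
$$a_{k+1}=a_k^2,\qquad M_k=\lceil\exp(a_k^{10})\rceil,\qquad t_k=n/a_k^9 .$$
Let $k_0$ be the first $k$ with $M_k\ge Cn$. For large $H$ one has $k_0\le\log n$ and $a_{k_0}^{13}\le(\log n)^3$. Call $\Lambda=\sum_{k\le k_0}\Lambda_k$ {\em admissible} if each $\Lambda_k$ is a profile of mass at most $t_k$, supported on at most $M_kt_k$ positions.

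By the Erd\H os--Tur\'an inequality, there are $\xi_0$ and $\rho>0$, depending only on $\delta$, with the following property. Any probability measure on $\T$ which vanishes on an interval of length $\delta$ has a Fourier coefficient of modulus at least $\rho$ at some frequency $1\le\xi\le\xi_0$.

\subsection{Admissible profiles}

\begin{lem}\label{A1}
Let $N\ge1$, and let $a_1$ be large in terms of $N,r,\alpha,\delta$. For every admissible $\Lambda$ there are $\xi_j\in\{1,\dots,\xi_0\}$ such that $Z=\sum_j\xi_jS_jg_j+G_{1/H}$, with $S=S_\Lambda$, satisfies $\Ent Z^{*N}\le-7\alpha n/8$.
\end{lem}

\begin{proof}
Implied constants depend only on $N,r,\delta$.

(i). {\em A measure on $\X$.} Put $w=\sum_ka_k^4\Lambda_k$. For $h\in\X$ consider the vector $f(h)=(e(\xi h\cdot g_j))_{j,\,1\le\xi\le\xi_0}$, with the semi-inner product $\langle f,z\rangle=\sum w_jf_{j,\xi}\overline{z_{j,\xi}}$. Then $\|f(h)\|^2\ll n/a_1^5$.

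For a probability measure $\nu$ on $\X$ write $f_\nu=\E_\nu f$. Choose $\nu$ to maximize $\Ent\nu+\|f_\nu\|^2$. The maximizer has full support, and by Lagrange multipliers $\nu(h)$ is proportional to $\exp(2\Re\langle f(h),f_\nu\rangle)$. Hence
\begin{equation}\label{atom}
\max\nu\le H^{-\alpha}e^{O(n/a_1)}.
\end{equation}
It also follows that, for any other probability measure $\nu'$ on $\X$,
$$\KL(\nu'\|\nu)=\Ent\nu-\Ent\nu'-2\Re\langle f_{\nu'}-f_\nu,f_\nu\rangle\ge\|f_{\nu'}-f_\nu\|^2,$$
where the inequality is the maximality of $\nu$. By the Gibbs variational principle,
\begin{equation}\label{subg}
\E_\nu\exp\big(\Re\langle f-f_\nu,z\rangle\big)\le\exp(\|z\|^2/4)\quad\text{for all }z.
\end{equation}

By the definition of $\X$, for each $j$ there is $\xi_j$ such that $c_j=\E_\nu e(\xi_jh\cdot g_j)$ has $|c_j|\ge\rho$. Put $\phi_j(h)=e(\xi_jh\cdot g_j)/c_j-1$. For fixed $h'$, the sum
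$$B_k(h,h')=N\sum_j\Lambda_{k,j}\phi_j(h)\overline{\phi_j(h')}$$
equals $\langle f(h)-f_\nu,z\rangle$ for a vector $z$ with $\|z\|^2\ll\sum_{w_j>0}\Lambda_{k,j}^2/w_j\le n/a_k^{13}$. So \eqref{subg} gives
\begin{equation}\label{second}
\E_{\nu\times\nu}|\exp B_k|\le\exp\big(O(n/a_k^{13})\big).
\end{equation}

(ii). {\em Correcting a random sample.} Let $S^k=S_{N\Lambda_k}$, $k\le k_0$, be independent. For a multiset $S$ put
$$\Pi_k(S,h)=\exp\Big(-N\sum_j\Lambda_{k,j}\phi_j(h)\Big)\prod_j(1+\phi_j(h))^{S_j}.$$
The Poisson generating function gives
$$\E\,\Pi_k(S^k,h)=1,\qquad \E\,\Pi_k(S^k,h)\overline{\Pi_k(S^k,h')}=\exp B_k(h,h').$$
Also $|\Pi_k(S,h)|\le e^{O(t_k)}$ if $S$ has at most $2Nt_k$ elements.

For $k=k_0,\dots,1$ in turn, we construct a multiset $\tilde S^k$ in the support of $\Lambda_k$, depending only on $S^k,\dots,S^{k_0}$, such that
\begin{equation}\label{good}
\sharp\tilde S^k\le2Nt_k,\qquad\Big|\E_\nu\prod_{l\ge k}\Pi_l(\tilde S^l,h)\Big|\ge2^{k-1-k_0}.
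\end{equation}
Fix $\tilde S^l$ for $l>k$, and let $\Theta$ be the $\nu$-average in \eqref{good} with $S^k$ in place of $\tilde S^k$. Then $|\E\Theta|\ge2^{k-k_0}$. By \eqref{second} and $t_{k+1}\le n/a_k^{13}$, we have $\E|\Theta|^2\le\exp(O(n/a_k^{13}))$. Moreover $\P(\sharp S^k>2Nt_k)\le e^{-t_k/3}$. So by the Paley--Zygmund inequality, $S^k$ itself satisfies \eqref{good} with probability at least $\exp(-O(n/a_k^{13}))$.

Let $\tilde S^k$ be a multiset nearest to $S^k$ which satisfies \eqref{good}. By Lemma \ref{blow},
$$\E\|S^k-\tilde S^k\|_1\ll n/a_k^{11}.$$
This integer vector is supported on a fixed set of at most $M_kt_k$ coordinates. Comparing its law with the law proportional to $M_k^{-\|\cdot\|_1}$, we get
\begin{equation}\label{corr}
\Ent(S^k-\tilde S^k)\le\log M_k\cdot\E\|S^k-\tilde S^k\|_1+M_kt_k\log\frac{M_k+1}{M_k-1}\ll\frac n{a_k}.
\end{equation}

(iii). {\em Conclusion.} Put
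$$v(y)=\sum_{h\in\X}\nu(h)\exp\Big(-N\sum_j\Lambda_j\phi_j(h)\Big)e(h\cdot y),$$
where $\Lambda_j=\sum_k\Lambda_{k,j}$. By \eqref{good}, the point $\tilde y=\sum_{k,j}\xi_j\tilde S^k_jg_j$ always lies in a fixed set of the form $\{|v|\ge e^{-O(t_1)}\}$. The function $v$ is $He^{O(t_1)}$-Lipschitz. By Parseval and \eqref{atom}, $\int|v|^2\le H^{-\alpha}e^{O(n/a_1)}$. Hence that set is covered by $H^{r-\alpha}e^{O(n/a_1)}$ balls of radius $1/H$.

Now $Z^{*N}$ is distributed as $\sum_{k,j}\xi_jS^k_jg_j+G_{\sqrt N/H}$. A ball containing $\tilde y$, together with the vectors $S^k-\tilde S^k$, determines it up to an error of mean square $O(H^{-2})$. Such an error has entropy at most $-rn+O(1)$. By \eqref{corr}, $\Ent Z^{*N}\le-\alpha n+O(n/a_1)$.
\end{proof}

Next we remove the multipliers $\xi_j$.

\begin{lem}\label{A2}
If $a_1$ is large, then $\Ent Y(\Lambda,1/H)^{*30}\le-3\alpha n/4$ for every admissible $\Lambda$.
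\end{lem}
\begin{proof}
Let $Q=\xi_0!$, let $R\ge30Q$ be a large integer, and apply Lemma \ref{A1} with $N=QR$. The increments of $\Ent Z^{*i}$ are non-increasing in $i$ and have sum at most $2rn$. So the increment at $i=R$ is at most $2rn/R$.

Put $U_\xi=\sum_{j:\,\xi_j=\xi}S_jg_j$. Since $\xi U_\xi$ is a summand of $Z$, we have $I(U_\xi;Z^{*R}+\xi U_\xi)\le2rn/R$. Take $Q/\xi$ such observations of the same $U_\xi$, with independent copies of $Z^{*R}$, and add them. This gives
$$I(U_\xi;Z^{*N}+QU_\xi)\le2rQn/R.$$
The $U_\xi$ are independent and their sum is $g(S_\Lambda)$. Let $U=g(S_\Lambda)^{*30}$. By Lemma \ref{ent}(1),
$$\Ent(Z^{*N}+QU)\le-7\alpha n/8+60\xi_0rQn/R\le-3\alpha n/4$$
for $R$ large in terms of $r,\alpha,\delta$. As $N\ge30Q^2$, the variable $Q\cdot Y(\Lambda,1/H)^{*30}$ is a summand of $Z^{*N}+QU$. Now use Lemma \ref{ent}(2).
\end{proof}

\subsection{A profile which controls all positions}

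\begin{lem}\label{A3}
There are an admissible $\Lambda$ and a density $\psi$ such that $Y=Y(\Lambda,1/H)$ satisfies $\KL(Y^{*30}+g_j\,\|\,\psi)\le\kappa$ for all $j<Cn$, where $\kappa$ depends only on $a_1$ and $r$.
\end{lem}
\begin{proof}
Among profiles $\Lambda_k$ with values in $M_k^{-1}\Z$, choose those maximizing
$$\Ent Y\Big(\sum_k\Lambda_k,1/H\Big)-2r\sum_ka_k^9|\Lambda_k|.$$
Comparison with the zero profiles shows that $|\Lambda_k|\le t_k$. So the maximum exists and $\Lambda=\sum\Lambda_k$ is admissible. Let $p$ be the density of $Y$.

Fix $k<k_0$ and write $M=M_k$. Given positions $j_1,\dots,j_M$, increase $\Lambda_k$ by $1/M$ at each of them. This adds to $Y$ a Poisson number of terms, which with probability $1/e$ is exactly one. By maximality and concavity of entropy, for $J$ uniform on $\{1,\dots,M\}$,
\begin{equation}\label{list}
I(J;Y+g_{j_J})\le6ra_k^9 .
\end{equation}

We now follow Feinstein's maximal code argument \cite{Fe}. Choose $j_1,j_2,\dots$ for as long as possible so that
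$$E_i=\Big\{p_{j_i}>M^2\sum_{l<i}p_{j_l}\Big\}\quad\text{satisfies}\quad\int_{E_i}p_{j_i}>20r/a_k.$$
For $l<i$ one has $\int_{E_i}p_{j_l}\le M^{-2}$. Suppose that $M$ positions can be chosen. Guess $J$ to be the largest $i\le M$ with $Y+g_{j_J}\in E_i$. This succeeds with probability at least $20r/a_k-1/M$, so Fano's inequality contradicts \eqref{list}. Thus the process stops earlier. The average $\psi_k$ of the chosen densities then satisfies
\begin{equation}\label{cover}
\P\big(p_j(Y+g_j)>M_k^3\psi_k(Y+g_j)\big)\le20r/a_k\quad\text{for all }j.
\end{equation}
For $k=k_0$, let $\psi_k$ be the average of all the $p_j$. Then the probability in \eqref{cover} is zero.

Let $\psi$ be the density proportional to $\sum_k2^{-k}\psi_k*p^{*29}$. Fix $j$ and take independent copies $Y_1,\dots,Y_{30}$ of $Y$. Let $(\mathbf k,\mathbf i)$ be the lexicographically first pair $(k,i)$ such that $p_j\le M_k^3\psi_k$ at the point $Y_i+g_j$. By \eqref{cover}, $\P(\mathbf k>k)\le(20r/a_k)^{30}$.

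The event $(\mathbf k,\mathbf i)=(k,i)$ contributes at most $M_k^3\psi_k*p^{*29}\le2^kM_k^3\psi$ to the density of $\sum Y_i+g_j$. The log-sum inequality with weights $2^{-k}/30$ therefore gives
$$\KL(Y^{*30}+g_j\,\|\,\psi)\le\E\log\big(30\cdot4^{\mathbf k}M_{\mathbf k}^3\big)\ll a_1^{10}+\sum_{k\ge1}a_k^{20}(20r/a_k)^{30}.$$
The series converges, which proves the lemma.
\end{proof}

\begin{proof}[Proof of Proposition \ref{pA}]
Let $Y$ be as in Lemma \ref{A3}. The variable $g(S_\lambda)$ is a sum of a Poisson number of independent terms. This number has mean $|\lambda|$ and entropy $O(\log n)$. By Lemma \ref{ent}(1),(3) and Lemma \ref{A2},
$$\Ent Y(\lambda,1/H)\le\Ent\big(Y^{*30}+g(S_\lambda)\big)\le-3\alpha n/4+\kappa|\lambda|+O(\log n).$$
Any $\ep_0\le\alpha/(5\kappa)$ will do.
\end{proof}

\section{Two probabilistic lemmas}

\subsection{Large deviations come from small sets}\

The first lemma says that a small proportion $\vartheta$ of the variables of a symmetric function has a subgaussian effect on it, unless some bounded set of variables has a visible effect. It is a variant of Bourgain's theorem \cite{Fr} and is close to the global hypercontractivity of \cite{KLLM}.

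\begin{lem}\label{boost}
Let $q\ge2$ be even and $\zeta,\omega>0$. There are $D,\tau,c>0$, depending only on $q,\zeta,\omega$, with the following property.

Let $x_1,\dots,x_{s+t}$ be i.i.d., with $\vartheta=s/t\le1/(4q)$, and let $f$ be a symmetric function of them with values in $[0,1]$. For $W\subset[s]=\{1,\dots,s\}$ put $f_W=\E[f\mid x_W,x_{s+1},\dots,x_{s+t}]$. Call $W$ {\em active} if $|W|\le D$ and $\E[(f_W-f_\emptyset)^2\mid x_W]>\tau$. If an active set exists with probability at most $c$, then
$$\P\big(|\E[f\mid x_{[s]}]-\E f|\ge\zeta\big)\le(16q\vartheta/\zeta^2)^{q/2}+\omega.$$
\end{lem}

\begin{proof}
Let $O=\{s+1,\dots,s+t\}$. Since $\binom sk\le\vartheta^k\binom tk$ and $f$ is symmetric, a sum over the $k$-subsets of $[s]$ can be compared with the same sum over $O$. Put
$$P=\sum f^T,\qquad R=\sum w_T,\qquad w_T=(4q)^{|T|}(f^T)^2,$$
both sums being over $T\subset[s]$ with $1\le|T|\le D$. The comparison gives $\E R\le4q\vartheta$. It also shows that $\E[f\mid x_{[s]}]-\E f-P$ has mean square at most $\vartheta^D\le8^{-D}$. Fix $D$ so that this remainder exceeds $\zeta/2$ in modulus with probability at most $\omega/2$.

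For non-empty $U\subset[s]$ with $|U|\le D$, the same comparison and orthogonality give
\begin{align*}
\sum_{T\supset U}\E[w_T\mid x_U]&\le(4q)^{D}\sum_{T'\subset O}\E[(f^{U\cup T'})^2\mid x_U]\\
&=(4q)^D\,\E\Big[\Big(\sum_{W\subset U}(-1)^{|U\setminus W|}(f_W-f_\emptyset)\Big)^2\ \Big|\ x_U\Big].
\end{align*}
This is always at most $(16q)^D$, and at most $(16q)^D\tau$ if $U$ has no active subset.

Put $K=2^{qD}(16q)^D$, and let $A\subset[s]$ with $|A|\le qD$. Sorting the sets $T$ according to $T\cap A$, we get $\E[R\mid x_A]\le1+K$ always, and $\E[R\mid x_A]\le4q\vartheta+K\tau$ if $A$ has no active subset. Expand $R^l=\sum w_{T_1}\cdots w_{T_l}$ and remove the factors one at a time, starting with $A=T_1\cup\dots\cup T_{l-1}$. This yields
$$\E R^q\le(1+K)^q,\qquad\E\big[R^{q/2};\ \text{no active set}\big]\le(4q\vartheta+K\tau)^{q/2}.$$
By Lemma \ref{bour} and the Cauchy--Schwarz inequality,
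$$\E P^q\le(4q\vartheta+K\tau)^{q/2}+c^{1/2}(1+K)^{q/2}.$$
Apply Markov's inequality at level $\zeta/2$, and take $\tau$ and $c$ small.
\end{proof}

\subsection{A selection lemma}\

The second lemma turns a rare event for a Poisson sample into a fairly likely one, by choosing the intensity at random on whole blocks.

Let a finite set $\Omega$ of positions be partitioned into blocks, and let $0<u\le1$. Let $\mu$ be the random profile equal to $\min\{u/U_B,1\}$ on each block $B$, where the $U_B$ are independent and uniform on $(0,1)$. Thus
\begin{equation}\label{mean}
u\le\mu_j\le1,\qquad\E\mu_j=u\big(1+\log(1/u)\big)\qquad(j\in\Omega).
\end{equation}

\begin{lem}\label{sel}
Let $S^1,\dots,S^k$ be independent Poisson samples of constant intensity $u$ on $\Omega$. Suppose that $S^1\times\dots\times S^k$ meets $\mathcal T\subset\Omega^k$ with probability at least $\varpi$. Let $\mu^1,\dots,\mu^k$ be independent copies of $\mu$, and let $\ell\ge1$ be an integer. Then with probability at least $\varpi-k2^{-\ell}$,
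$$\P\big(S_{\mu^1}\times\dots\times S_{\mu^k}\text{ meets }\mathcal T\ \big|\ \mu^1,\dots,\mu^k\big)\ge(8\ell)^{-k}.$$
\end{lem}

\begin{proof}
Let $\varphi(S)$ be the probability that $S$ meets some independent random subset of $\Omega$. Such a function is monotone and subadditive. We claim that, for $S$ of intensity $u$ and $a>0$,
\begin{equation}\label{step}
\P\big(\E[\varphi(S_\mu)\mid\mu]\ge a/(8\ell)\big)\ge\P(\varphi(S)\ge a)-2^{-\ell}.
\end{equation}
Put $a'=a/(2\ell)$. If $\P(\varphi(S)\ge a')\ge1/2$, the left side equals $1$, because $\mu\ge u$. So assume the contrary.

Scan the blocks in order, closing a group of blocks as soon as the part of $S$ in it has $\varphi\ge a'$. By independence, $\ell$ groups are closed with probability at most $2^{-\ell}$. Suppose that $\varphi(S)\ge a$ and $\varphi(S\cap B)<a'$ for all $B$. Then each closed group has $\varphi<2a'$, so $\ell$ groups are indeed closed. Writing $p_B=\P(\varphi(S\cap B)\ge a')$, we conclude that
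$$\P(U_B\le p_B\text{ for some }B)=1-\prod_B(1-p_B)\ge\P(\varphi(S)\ge a)-2^{-\ell}.$$
Suppose $U_B\le p_B$. If $\mu\ge u/p_B$ on $B$, then $S_\mu$ contains $\lfloor1/p_B\rfloor$ independent copies of $S\cap B$, and $\E[\varphi(S_\mu)\mid\mu]\ge(1-e^{-1/2})a'$. Otherwise $\mu=1$ on $B$, and $\E[\varphi(S_\mu)\mid\mu]\ge(1-1/e)\varphi(B)\ge a'/2$. This proves \eqref{step}.

Let $\Psi_d$ be the probability that $S_{\mu^1}\times\dots\times S_{\mu^d}\times S^{d+1}\times\dots\times S^k$ meets $\mathcal T$, given $\mu^1,\dots,\mu^d,S^{d+1},\dots,S^k$. As a function of $S^d$, $\Psi_{d-1}$ has the form $\varphi$. So \eqref{step} gives
$$\P\big(\Psi_d\ge(8\ell)^{-d}\big)\ge\P\big(\Psi_{d-1}\ge(8\ell)^{1-d}\big)-2^{-\ell},$$
and the lemma follows.
\end{proof}

\section{Invariance part}

In this section $\theta$ is arbitrary. For a smooth $Y$ with density $p$, put
$$V_j(Y)=\int\frac{(p-p_j)^2}{2(p+p_j)}\in[0,1],\qquad F=F_{j,Y}=\frac{p_j}{p+p_j}.$$
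A direct computation and the Cauchy--Schwarz inequality give
\begin{equation}\label{V}
\E F(Y+g_j)-\E F(Y)=V_j(Y),\qquad\|p-p_j\|_1\le2\sqrt{V_j(Y)}.
\end{equation}
Like $\KL$, the quantity $V_j$ is an $f$-divergence. So it is convex in the law of $Y$, and it does not increase when an independent variable is added to $Y$.

Given $\beta>0$, let $m=\lfloor\beta n\rfloor$. A {\em block} is now a set of positions $[im,(i+1)m)$.

\begin{pro}\label{pB}
Let $\ep,\zeta\in(0,1)$ and $B\ge1$. There is $C$ such that the following holds for every sufficiently small $\beta$ and all large $H$. For every $\theta$ there are a profile $\lambda$ supported in $[0,Cn)$ with $|\lambda|\le18\ep n$, and $\lceil Bn/m\rceil$ blocks in $[0,Cn)$, such that
$$V_j\big(Y(\lambda,b^{4m}/H)\big)\le2\zeta\quad\text{for every $j$ in these blocks.}$$
\end{pro}

The relation $g_{j+1}=bg_j$ is used through the next lemma. If $\lambda$ is constant on blocks, put $\lambda^+_j=\lambda_j+\lambda_{j-m}+\lambda_{j-2m}$, where terms of negative index are zero.

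\begin{lem}\label{shift}
Let $\lambda$ be constant on blocks, $Y=Y(\lambda,\sigma)$ and $Y^+=Y(\lambda^+,b^{2m}\sigma)$. If $j$ lies in the block following that of $i$, then
$$V_j(Y^+)\le V_i(Y),\qquad\KL(Y^++g_j\|Y^+)\le\KL(Y+g_i\|Y).$$
\end{lem}
\begin{proof}
Here $0<j-i<2m$. Multiplication by $b^{j-i}$ sends $g_i$ to $g_j$ and $Y$ to a summand of $Y^+$. Apply the data processing inequality.
\end{proof}

We now prove Proposition \ref{pB}. Let $C_1$ be large and $C=C_1+1$. Let $L$ be the least multiple of $m$ with $L\ge C_1n$, and let $\Omega=[m,m+L)$. Below, a {\em constant} is a positive number depending only on $r,\ep,\zeta$. In particular it does not depend on $C_1$ or $\beta$.

\subsection{A background variable}\

Put $\kappa=2r/\ep$. Among profiles supported in $[0,L)$ and constant on blocks, let $\lambda^0$ maximize $\Ent Y(\lambda,1/H)-\kappa|\lambda|$. Comparison with zero gives $|\lambda^0|\le\ep n$.

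The derivative of the density $p$ with respect to $\lambda_i$ is $p_i-p$. So the derivative of the entropy is $\KL(p_i\|p)$. By maximality, every block of $[0,L)$ contains an $i$ with $\KL(p_i\|p)\le\kappa$. Put $Y_0=Y((\lambda^0)^+,b^{2m}/H)$. By Lemma \ref{shift},
\begin{equation}\label{klb}
\KL(Y+g_i\|Y)\le\kappa\quad\text{for all }i\in\Omega,\text{ whenever $Y_0$ is a summand of }Y.
\end{equation}

\begin{lem}\label{drop}
Let $Y_0$ be a summand of $Y$ and $F=F_{j,Y}$. Let $T$ be a multiset of at most $D$ elements of $\Omega$ with
\begin{equation}\label{eff}
\E\big(F(Y+g(T))-F(Y)\big)^2\ge\tau/2.
\end{equation}
If $\varsigma$ is uniform on $\{0,1\}$, then $V_j(Y+\varsigma g(T))\le V_j(Y)-c_1$, where $c_1=c_1(\kappa,D,\tau)>0$.
\end{lem}
\begin{proof}
By \eqref{klb} and at most $D$ applications of Lemma \ref{ent}(4), there is $K=K(\kappa,D,\tau)\ge1$ such that $\P(Y\in E)\le1/K$ implies $\P(Y+g(T)\in E)\le\tau/4$. Let a tilde denote translation of a function by $g(T)$, and take $E=\{p<\tilde p/K\}$. We find that $p(Y+g(T))\ge p(Y)/K$ with probability at least $1-\tau/4$.

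With $u=(p+p_j)/2$ one has $V_j(Y)=\int u(2F-1)^2$. Therefore
$$V_j(Y)-V_j(Y+\varsigma g(T))=\int\frac{2u\tilde u}{u+\tilde u}(F-\tilde F)^2\ge\frac12\int\min\{p,\tilde p\}(F-\tilde F)^2\ge\frac\tau{8K}.\qedhere$$
\end{proof}

\subsection{Finding effective multisets}\

Let $x_1,x_2,\dots$ be i.i.d. With probability $1/2$, $x_a$ is uniform in $\Omega$. Otherwise it is a blank symbol, and then $g_{x_a}=0$. Put $X_s=g_{x_1}+\dots+g_{x_s}$. The number of blanks is binomial, so the laws of $X_s$ and $X_{s-1}$ differ by $O(s^{-1/2})$ in total variation.

Put $t=\lfloor\ep n\rfloor$, $\eta=10^{-5}\zeta^3$ and $G=G_{1/H^2}$. The increments of $\Ent(X_s+G)$ are non-negative and have sum at most $3rn$. Since the harmonic series diverges, there are a constant $\vartheta_0$ and an $s$ with $\vartheta=s/t\in[\vartheta_0,\eta]$ such that
$$I(x_s;X_s+G)=\Ent(X_s+G)-\Ent(X_{s-1}+G)\le\eta/\vartheta.$$
Fix this $s$. By Markov's inequality, at least half of the $j\in\Omega$ satisfy
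\begin{equation}\label{goodj}
\KL(g_j+X_{s-1}+G\,\|\,X_s+G)\le4\eta/\vartheta.
\end{equation}
Call these $j$ {\em good}.

\begin{lem}\label{find}
There are constants $D,\tau,c$ with the following property. Let $j$ be good, and let $Y=Y_0+U+X_{s+t}$ with $U$ arbitrary. Suppose $V_j(Y)\ge\zeta$. Call a multiset $T$ in $\Omega$ {\em effective} if $1\le\sharp T\le D$ and \eqref{eff} holds. Then a sample $x_1,\dots,x_s$ contains an effective multiset with probability at least $c$.
\end{lem}

\begin{proof}
Put $f(x_1,\dots,x_{s+t})=\E[F(Y)\mid x_1,\dots,x_{s+t}]$ and $\Gamma(y)=\E F(Y_0+U+X_t+y)$. Then $\E[f\mid x_{[s]}]=\Gamma(X_s)$. The function $\Gamma$ takes values in $[0,1]$. It is $O(H)$-Lipschitz, because $G_{1/H}$ is a summand of $Y_0$.

By \eqref{V}, $\E\Gamma(g_j+X_{s-1}+G)\ge\E f+\zeta-o(1)$. So $g_j+X_{s-1}+G$ lies in $\{\Gamma\ge\E f+\zeta/2\}$ with probability at least $\zeta/3$. By \eqref{goodj} and Lemma \ref{ent}(4), $X_s+G$ lies there with probability at least
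$$\omega_1=\exp\big(-15\eta/(\zeta\vartheta)\big)\in[e^{-1/\vartheta_0},e^{-15}].$$
Hence
\begin{equation}\label{tail}
\P\big(\Gamma(X_s)\ge\E f+\zeta/3\big)\ge\omega_1-o(1).
\end{equation}

Let $q$ be the largest even integer not exceeding $\zeta^2/(400\vartheta)$. Then $\zeta^2/(500\vartheta)\le q\le1/\vartheta_0$. Apply Lemma \ref{boost} with $\zeta/3$ in place of $\zeta$ and with $\omega=e^{-1/\vartheta_0}/2$. Since $q$ is bounded, $D,\tau,c$ may be taken to be constants. The bound in that lemma is at most
$$e^{-q/2}+\omega\le\omega_1^6+\omega_1/2,$$
which is incompatible with \eqref{tail}. So with probability greater than $c$ there is an active set $W$.

Let $T$ be the multiset of non-blank $x_a$ with $a\in W$, and regard it as fixed. Then $f_W-f_\emptyset$ differs by $o(1)$ from the conditional expectation of $F(Y+g(T))-F(Y)$ given $x_{s+1},\dots,x_{s+t}$. By Jensen's inequality, \eqref{eff} holds. In particular $T$ is non-empty, so it is effective.
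\end{proof}

\subsection{Proof of Proposition \ref{pB}}\

Put
$$u_0=\frac{\ep n}L,\qquad u=\frac{u_0}{(\log C_1)^2},\qquad\varpi=\frac{c}{2D(\log C_1)^{2D}},\qquad\ell=\Big\lceil\log_2\frac{2D}\varpi\Big\rceil.$$
Thus $\ell\ll\log\log C_1$. Let $\mu$ be the random profile of Section 4.2 for this $u$ and the blocks of $\Omega$.

(i). {\em One round.} Let $j$ and $Y$ be as in Lemma \ref{find}. A Poisson sample of intensity $u_0$ on $\Omega$ has at least $s$ points with probability $1-o(1)$. So for some $k\le D$, it contains an effective multiset of size $k$ with probability at least $c/(2D)$. Give each of its points independently at most one of the colours $1,\dots,k$, each with probability $u/u_0$. The colour classes are independent samples of intensity $u$. With probability at least $\varpi$, their product contains an effective $k$-tuple.

Let $\mu^1,\dots,\mu^D$ be independent copies of $\mu$, and put $\mu'=\frac12\sum\mu^d$. By Lemma \ref{sel}, with probability at least $\varpi/2$ the profile $\mu'$ has the following property: $S_{2\mu'}$ contains an effective multiset with probability at least $(8\ell)^{-D}$.

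Fix such a $\mu'$. The sample $S_{\mu'}$ is obtained from $S_{2\mu'}$ by tossing a fair coin for each point. Condition on $S_{2\mu'}$, and select an effective $T$ in it if there is one. Condition also on the coins outside $T$, and on whether the coins in $T$ all agree. They agree with probability at least $2^{-D}$. In that case $g(S_{\mu'})$ is a fixed point plus $\varsigma g(T)$. By convexity and Lemma \ref{drop},
$$V_j\big(Y+g(S_{\mu'})\big)\le V_j(Y)-c_2\ell^{-D}$$
for a constant $c_2$.

(ii). {\em Iteration.} Start from $Y_0+X_{s+t}$ and perform $R=\lfloor\ell^D/c_2\rfloor+1$ rounds with independent profiles $\mu'$. Let $\mu^*$ be their sum. Since $U$ is arbitrary in Lemma \ref{find}, step (i) applies in every round in which $V_j\ge\zeta$ still holds. As $V_j\le1$, for each good $j$ we have
\begin{equation}\label{kill}
V_j\big(Y_0+X_{s+t}+g(S_{\mu^*})\big)<\zeta
\end{equation}
with probability, over $\mu^*$, at least
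$$(\varpi/2)^R\ge\exp\big(-O((\log\log C_1)^{D+1})\big)\ge C_1^{-1/2}.$$

By \eqref{mean}, $\E|\mu^*|\ll RD\ep n/\log C_1$. Fix $C_1\ge16B^2$ so large that the last display holds and $\E|\mu^*|\le\ep n/2$. The variance of $|\mu^*|$ is at most $RDLm$. So for small $\beta$, Chebyshev's inequality gives $\P(|\mu^*|>\ep n)\le\frac12C_1^{-1/2}$. Averaging over the good $j$, we find a profile $\mu^*$ with $|\mu^*|\le\ep n$ for which \eqref{kill} holds for at least $\frac14LC_1^{-1/2}\ge Bn$ positions. These positions meet at least $\lceil Bn/m\rceil$ blocks.

(iii). {\em Filling the blocks.} Let $\lambda^1$ be the uniform profile on $\Omega$ of mass $2\ep n$. Then $g(S_{\lambda^1})$ is distributed as $X_N$ with $N$ Poisson of mean $4\ep n$, and $N\ge s+t$ with probability $1-o(1)$. Put $\lambda^2=(\lambda^0)^++\lambda^1+\mu^*$. This profile is constant on blocks and has mass at most $6\ep n$. By convexity, $V_j(Y(\lambda^2,b^{2m}/H))\le2\zeta$ at the positions found in (ii).

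Finally take $\lambda=(\lambda^2)^+$ and apply Lemma \ref{shift}. All positions used are less than $L+4m\le Cn$. \qed

\section{Counting part}

\subsection{Proof of Theorem \ref{t2}}\

Let $\ep_0$ be given by Proposition \ref{pA}. Put $\ep=\ep_0/18$ and $B=2(A+r)$. Choose $\zeta$ with $2b^2\sqrt{2\zeta}\,(B+1)\le\alpha/8$. Apply Proposition \ref{pB} with $\beta\le1$ so small that $4r\beta\log b\le\min\{\alpha,1\}/10$. We obtain $C$, a profile $\lambda$, and $p=\lceil Bn/m\rceil$ blocks starting at $j_1<\dots<j_p$. Note that $p$ is bounded and $pm\le(B+1)n$.

Let $Y=Y(\lambda,b^{4m}/H)$. By Lemma \ref{ent}(1),(2) and Proposition \ref{pA},
$$\Ent Y\le\Ent Y(\lambda,1/H)+4rm\log b+O(1)\le-3\alpha n/8.$$

For $j$ in the chosen blocks, let $d_j$ be independent uniform digits in $\{0,\dots,b-1\}$, and put $\Delta=\sum d_jg_j$. Fix such a $j$. Let $\rho_d$ be the density of $Y+dg_j$, and let $\bar\rho$ be the mean of these $b$ densities. By \eqref{V}, $\|\rho_d-\bar\rho\|_1\le2b\sqrt{2\zeta}$. Since $|\rho_d-\bar\rho|\le b\bar\rho$,
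$$I(d_j;Y+d_jg_j)\le\max_d\int\frac{(\rho_d-\bar\rho)^2}{\bar\rho}\le2b^2\sqrt{2\zeta}.$$
Therefore $\Ent(\Delta+G_{1/H})\le\Ent(Y+\Delta)\le-\alpha n/4$. By Jensen's inequality and Parseval's identity,
$$\sum_{h\in\Z^r}|\E e(h\cdot\Delta)|^2\exp\big(-4\pi^2\,h\cdot h/H^2\big)\ge H^{\alpha/4}.$$
The term $h=0$, the terms with $|h|>H\log H$, and the terms with $|\E e(h\cdot\Delta)|<H^{-r}$ contribute $O(1)$ in total. So some $h$ with $0<|h|\le H\log H$ satisfies
$$H^{-r}\le\prod_{i=1}^p\Big|b^{-m}\sum_{0\le d<b^m}e(d\,b^{j_i}h\cdot\theta)\Big|\le\prod_{i=1}^p\frac{b^{-m}}{\max\{\|b^{j_i}h\cdot\theta\|,b^{-m}\}}.$$
Since $b^{pm}\ge H^{A+r}$, this gives \eqref{runs}. \qed

\subsection{Proof of Theorem \ref{t1}}\

We first rewrite \eqref{runs}. Put $x=h\cdot\theta$, $N=j_p$ and $j_0=z_0=0$. For $i\ge1$, let $z_i$ be the largest integer in $[0,m]$ with $\|b^{j_i}x\|\le b^{-z_i}$. Let $P_i$ be the integer nearest to $b^{j_i}x$, and put
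$$u_0=P_0,\qquad u_i=P_i-b^{j_i-j_{i-1}}P_{i-1},\qquad U_i=b^{N-j_i}u_i.$$
Then $\sum_{i=0}^pU_i=P_p$. For $i\ge1$ we have $|u_i|\le B_i:=2b^{j_i-j_{i-1}-z_{i-1}}$, and $B_i\ge1$. By \eqref{runs},
\begin{equation}\label{prod}
\Big|b^Nx-\sum_{i=0}^pU_i\Big|\cdot b^{-N}\prod_{i=1}^pB_i\le2^pb^{-(z_1+\dots+z_p)}\ll H^{-A}.
\end{equation}

Now take $C$ from Theorem \ref{t2} with $\alpha=\ep$ and $A=2r+1$. Suppose that Theorem \ref{t1} fails along a sequence $H\to\infty$. We may assume that $p$ is constant along it. Consider the non-zero integer vectors
$$X=(b^Nh_1,\dots,b^Nh_r,U_0,\dots,U_p),\qquad|X|\le H^{O(1)},$$
and the form $\mathcal L(X)=\sum_{a\le r}\theta_aX_a-\sum_{a>r}X_a$. Let $\Sigma$ consist of the primes dividing $b$.

Let $\mathcal W$ be a rational subspace of least dimension $d$ which contains $X$ for infinitely many $H$. Choose a maximal subset of $X_1,\dots,X_r$ which is linearly independent on $\mathcal W$. It is non-empty; say it contains $X_1$. Extend it by further coordinates to a coordinate system $\mathcal B$ on $\mathcal W$. In this system, the coefficient of $X_1$ in $\mathcal L$ lies in $\theta_1+\Q+\Q\theta_2+\dots+\Q\theta_r$. So it is non-zero, and $\mathcal L$ together with the other coordinates in $\mathcal B$ is an independent system of forms.

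We have $|X_1|_\Sigma\le b^{-N}$. The quantity $|X_a||X_a|_\Sigma$ is $O(H^2)$ for $a\le r+1$, and is at most $B_i$ for the coordinate $U_i$ with $i\ge1$. By \eqref{prod},
$$|\mathcal L(X)|\,|X_1|_\Sigma\prod_{a\in\mathcal B,\ a\ne1}|X_a||X_a|_\Sigma\ll H^{2r-A}=H^{-1}.$$
If $d=1$, the left side is bounded away from zero, which is absurd. If $d\ge2$, Theorem \ref{sub} places $X$ in a proper subspace of $\mathcal W$ for infinitely many $H$. This contradicts the choice of $\mathcal W$. \qed

\subsection{Proof of Corollary \ref{c1}}\

(1) A word of length $k$ follows the $j$-th digit of $x$ exactly when $b^jx$ lies in a certain interval of length $b^{-k}$ modulo one.

(2) Take an integral basis $1,\theta_1,\dots,\theta_r$. An integer whose conjugates are bounded by $H$ has coordinates $O(H)$. If it lies in $[0,1]$, then its last $r$ coordinates leave at most two choices for it. Apply Theorem \ref{t1} with $b=3$ and $I_j=(1/3,2/3)$.

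(3) Let $H/2<|h|\le H$, and let $h\cdot\theta$ be within $|h|^{-v}$ of $\K+\Z$. If $v$ is large in terms of $C$, then $3^jh\cdot\theta\notin(4/9,5/9)$ modulo one for all $j<C\log H$. So for $v\ge v_0(\ep)$ and large $H$, there are at most $H^\ep$ such $h$. Summing over dyadic $H$ bounds the dimension by $\ep/v$. \qed

\subsection{Proof of Theorem \ref{t3}}\

Let $\ep<1$, and take $C$ from Theorem \ref{t2} with $r=1$, $\alpha=\ep/3$ and $A=3$. Suppose that infinitely many $q$ have more than $q^\ep$ such residues. Put $H=q^{1-\ep/2}$ and $\theta=1/q$. Some interval of length $H$ contains at least $H^{\ep/3}$ of the residues. After translating the $I_j$, Theorem \ref{t2} applies. It gives $x=h/q=h'/q'$ in lowest terms, with $q'\ge q/|h|\to\infty$.

Repeat the argument of Section 6.2 with $X=(b^Nh',q'U_0,\dots,q'U_p)$ and $\mathcal L(X)=X_1-\sum_{a>1}X_a$, adding the given primes to $\Sigma$. On $\mathcal W$, the coordinate $X_1$ is not a rational combination of the others, since otherwise $q'$ would divide a fixed non-zero integer. So $X_1$ has coefficient $1$ in $\mathcal L$ in the system $\mathcal B$. By \eqref{prod}, the product is now $\ll qH^{-3}\le H^{-1}$, and we reach the same contradiction.

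The dimension statement follows as in Corollary \ref{c1}(3). \qed

\section{Further words on Mahler's questions}

Theorem \ref{t1} is false for some irrational numbers, so an exceptional case like \eqref{runs} is unavoidable in Theorem \ref{t2}.

\begin{lem}
Let $a>0$ be irrational and $\theta=\sum_{k\ge1}\lfloor ka\rfloor3^{-k}$. Then $\theta$ is irrational and $N_\theta(H)\gg H^\gamma$ for large $H$.
\end{lem}
\begin{proof}
Let $J_i=[1-\{ia\},1)$. Then $\mathbf 1_{J_i}(\{ka\})=\lfloor(k+i)a\rfloor-\lfloor ka\rfloor-\lfloor ia\rfloor$, so
$$2\sum_{k\ge1}\mathbf 1_{J_i}(\{ka\})3^{-k}\equiv2(3^i-1)\theta\pmod1.$$
The left endpoints of $J_1,\dots,J_N$ cut $[0,1)$ into $N+1$ intervals. Let $U$ be any union of these which omits the first. Then $\mathbf 1_U=\sum c_i\mathbf 1_{J_i}$ with $c_i\in\{0,\pm1\}$. So the point $2\sum_k\mathbf 1_U(\{ka\})3^{-k}$ of $\K$ equals $h\theta$ modulo one, for some $|h|\le3^{N+1}$. These $2^N$ points are distinct modulo one, since the sequence $\{ka\}$ is dense. Both claims follow.
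\end{proof}

In particular, Theorem \ref{t1} contains the known transcendence of these Sturmian numbers \cite{FM}.

\begin{rem}
The results above have three limitations.
\begin{itemize}
\item They do not answer Mahler's transcendence question. That would require improving $N_\theta(H)=H^{o(1)}$ to $o(\log H)$. Our entropy estimates do not detect sets of subpolynomial size.
\item The constant $C$ is effective. The threshold for $H$ in Theorem \ref{t1} is not, because of the Subspace Theorem.
\item Theorem \ref{t2} treats one group at a time. With $\theta=1/q$, it restricts the denominators carrying at least $q^\alpha$ points of $\K$. It says nothing about denominators carrying only a few, so it does not by itself settle the counting conjectures of \cite{BFR,TWW}.
\end{itemize}
\end{rem}

\begin{thebibliography}{99}
\bibitem{AB} B. Adamczewski and Y. Bugeaud, On the complexity of algebraic numbers I, Ann. of Math. 165 (2007).
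\bibitem{AP} N. Alon and Y. Peres, Uniform dilations, Geom. Funct. Anal. 2 (1992).
\bibitem{BHZ} T. B\'enard, W. He and H. Zhang, Khintchine dichotomy for self-similar measures, arXiv:2409.08061.
\bibitem{BP} D. Berend and Y. Peres, Asymptotically dense dilations of sets on the circle, J. London Math. Soc. 47 (1993).
\bibitem{BG} E. Bombieri and W. Gubler, Heights in Diophantine Geometry, Cambridge Univ. Press, 2006.
\bibitem{BFR} R. Broderick, L. Fishman and A. Reich, Intrinsic approximation on Cantor-like sets, a problem of Mahler, Mosc. J. Comb. Number Theory 1 (2011).
\bibitem{BD} Y. Bugeaud and A. Durand, Metric Diophantine approximation on the middle-third Cantor set, J. Eur. Math. Soc. 18 (2016).
\bibitem{Ch} M.-C. Chang, A polynomial bound in Freiman's theorem, Duke Math. J. 113 (2002).
\bibitem{CVY} S. Chow, P. Varj\'u and H. Yu, Counting rationals and diophantine approximation in missing-digit Cantor sets, arXiv:2402.18395.
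\bibitem{CY} S. Chow and H. Yu, On a conjecture of Velani, arXiv:2610.28839.
\bibitem{CZ} P. Corvaja and U. Zannier, Some new applications of the Subspace Theorem, Compositio Math. 131 (2002).
\bibitem{CT} T. Cover and J. Thomas, Elements of Information Theory, 2nd ed., Wiley, 2006.
\bibitem{Dav} E. Daviaud, Intrinsic Diophantine approximation by rationals of height with a bounded number of distinct prime factors, arXiv:2602.02379.
\bibitem{Fe} A. Feinstein, A new basic theorem of information theory, IRE Trans. Inform. Theory 4 (1954).
\bibitem{FM} S. Ferenczi and C. Mauduit, Transcendence of numbers with a low complexity expansion, J. Number Theory 67 (1997).
\bibitem{Fr} E. Friedgut, Sharp thresholds of graph properties, and the $k$-SAT problem, with an appendix by J. Bourgain, J. Amer. Math. Soc. 12 (1999).
\bibitem{KV} V. Kaimanovich and A. Vershik, Random walks on discrete groups: boundary and entropy, Ann. Probab. 11 (1983).
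\bibitem{KLLM} P. Keevash, N. Lifshitz, E. Long and D. Minzer, Hypercontractivity for global functions and sharp thresholds, J. Amer. Math. Soc. 37 (2024).
\bibitem{Ku} S. Kudekar, S. Kumar, M. Mondelli, H. Pfister, E. \c Sa\c so\u glu and R. Urbanke, Reed--Muller codes achieve capacity on erasure channels, IEEE Trans. Inform. Theory 63 (2017).
\bibitem{LSV} J. Levesley, C. Salp and S. Velani, On a problem of K. Mahler: Diophantine approximation and Cantor sets, Math. Ann. 338 (2007).
\bibitem{M73} K. Mahler, Arithmetical properties of the digits of the multiples of an irrational number, Bull. Austral. Math. Soc. 8 (1973).
\bibitem{M84} K. Mahler, Some suggestions for further research, Bull. Austral. Math. Soc. 29 (1984).
\bibitem{Mar} K. Marton, A simple proof of the blowing-up lemma, IEEE Trans. Inform. Theory 32 (1986).
\bibitem{OD} R. O'Donnell, Analysis of Boolean Functions, Cambridge Univ. Press, 2014.
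\bibitem{TWW} B. Tan, B. Wang and J. Wu, Mahler's question for intrinsic Diophantine approximation on triadic Cantor set: the divergence theory, arXiv preprint, 2021.
\end{thebibliography}

\end{document}
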